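\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,tikz}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thmi}{Theorem}
\newtheorem{cori}{Corollary}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\bC}{\mathbf C}
\newcommand{\bN}{\mathbf N}
\newcommand{\bB}{\mathbf B}
\newcommand{\bM}{\mathbf M}
\newcommand{\bA}{\mathbb A}
\newcommand{\rI}{\mathrm I}
\newcommand{\SI}{\mathrm{SI}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\cG}{\overline{\mathcal G}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fc}{\mathfrak c}
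\newcommand{\fd}{\mathfrak d}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fr}{\mathfrak r}
\DeclareMathOperator{\ind}{index}
\DeclareMathOperator{\tr}{tr}

\title{Lagrangians, SO(3)-instantons and Quantum Cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Atiyah--Floer isomorphism for admissible $\SO(3)$-bundles is shown to be linear over the entire integral quantum cohomology ring. The operator of a point corresponds to quantum multiplication by the point class when the genus is at least three, and the corrections in genus one and two are determined.
\end{abstract}

\tableofcontents

\section{Introduction}

Both sides of the Atiyah--Floer conjecture come with rings of operators. A surface in a 3-manifold acts on instanton Floer homology through the $\mu$-classes of Donaldson theory and, more generally, through the Floer ring of the surface times a circle. Lagrangian Floer homology is a module over the quantum cohomology of the ambient symplectic manifold. For admissible $\SO(3)$-bundles, Daemi, Fukaya and Lipyanskiy \cite{DFL} constructed an isomorphism between the underlying groups and compared the operators of degrees two and three. This paper compares the entire module structures, over the integers.

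\subsection*{Main Results}

Let $(Y_\#,E_\#)=(Y,E)\cup_{(\Sigma,F)}(Y',E')$ be an admissible splitting in the sense of \cite{DFL}. Thus $Y$ and $Y'$ are connected, their common boundary $\Sigma$ has two components $\Sigma_0$ and $\Sigma_1$, and the $\SO(3)$-bundle $F$ is non-trivial on both. As in \cite{DFL}, we assume throughout that the perturbed flat connections on $E$ and $E'$ give embedded Lagrangians $L$ and $L'$ in the moduli space $\mathcal M(\Sigma,F)$ of flat connections. The main theorem of \cite{DFL} gives an isomorphism $\bN:C_G\to C_S$ from the instanton Floer complex to the Floer complex of $(L,L')$, and hence an isomorphism of relatively $\Z/4$-graded groups
\[
\bN:\rI_*(Y_\#,E_\#)\to \SI_*(Y_\#,E_\#).
\]
Both groups vanish if $\Sigma$ contains a sphere, and we exclude this case.

Let $C$ be a closed connected oriented surface of genus $g\geq1$, and let $\mathcal M(C)$ be its moduli space of flat connections on the non-trivial bundle. We write
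\[
QH^*(\mathcal M(C))=H^*(\mathcal M(C);\Z)\otimes\Z[q^{\pm1}],\qquad \deg q=4,
\]
for its quantum cohomology, and $\bA^*(C)$ for the $\Z$-graded integral instanton Floer ring of $S^1\times C$. If $C$ is a component of $\Sigma$, then $z\in\bA^*(C)$ gives an operator $m^G_z$ on $C_G$, and $a\in QH^*(\mathcal M(C))$ gives an operator $m^S_a$ on $C_S$. Both are defined up to chain homotopy. The variable $q$ turns out to act by a single sign $\epsilon_C$. For $g\geq 2$, this sign records whether attaching a sphere in $\mathcal M(C)$ preserves the orientations of \cite{DFL}. The convention for $g=1$ is given in Subsection \ref{mu-sec}.

\begin{thmi}\label{main}
For every $C$ there is an isomorphism of graded rings $\Psi:QH^*(\mathcal M(C))\to\bA^*(C)$ with the following property. For every splitting as above which has $C$ as a component of $\Sigma$, and every $a\in QH^*(\mathcal M(C))$, there is a chain homotopy over $\Z$
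\[
\bN\circ m^G_{\Psi(a)}\simeq m^S_a\circ\bN .
\]
Consequently, with coefficients in any commutative ring, $\bN$ is an isomorphism of modules over
\[
QH^*(\mathcal M(\Sigma,F))=QH^*(\mathcal M(\Sigma_0))\otimes QH^*(\mathcal M(\Sigma_1)).
\]
\end{thmi}

The theorem applies to every connected oriented surface $C\subset Y_\#$ on which $E_\#$ is non-trivial. Indeed, cut $Y_\#$ along $C$ and choose a Heegaard surface separating the two copies of $C$. The two sides are compression bodies, whose Lagrangians are embedded by \cite[\S2.4]{DFL}.

The universal $\SO(3)$-bundle $\mathbb F$ determines integral classes of degrees $2$, $3$ and $4$:
\[
\alpha=-\tfrac12\,p_1(\mathbb F)/[C],\qquad \psi_\ell=-\tfrac14\,p_1(\mathbb F)/\ell\quad(\ell\in H_1(C;\Z)),\qquad \beta=p_1(\mathbb F)/[\mathrm{pt}].
\]
Each such class $c$ gives an operator $\mu(c)$ on $C_G$ by cutting down instanton moduli spaces. Theorem 4 of \cite{DFL} says that $\bN$ intertwines $\mu(c)$ and $m^S_c$ on rational homology for $c=\alpha$ and $c=\psi_\ell$. Its authors expect the same for all classes in $H_*(\Sigma)$ and all coefficient rings. They also explain that bubbling along the matching line obstructs their proof in the case of a point. The next theorem settles this question.

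\begin{thmi}\label{mu-thm}
Let $C$ be a component of $\Sigma$ of genus $g$. Set $r_1=-8$, $r_2=4$, and $r_g=0$ for $g\geq3$. Over $\Z$, and hence over every commutative ring, there are chain homotopies
\[
\bN\circ\mu(\alpha)\simeq m^S_\alpha\circ\bN,\qquad
\bN\circ\mu(\psi_\ell)\simeq m^S_{\psi_\ell}\circ\bN,\qquad
\bN\circ\mu(\beta)\simeq(m^S_\beta+r_g\epsilon_C)\circ\bN .
\]
\end{thmi}

\begin{cori}\label{sharp}
If $g\leq 2$ and $\rI_*(Y_\#,E_\#)\otimes\Q\neq0$, then no isomorphism from $\rI_*(Y_\#,E_\#)$ to $\SI_*(Y_\#,E_\#)$ intertwines $\mu(\beta)$ and $m^S_\beta$.
\end{cori}

In \cite[\S2.4]{DFL}, the orientations are made compatible with attaching spheres for one of the two components of $\Sigma$. In general one cannot do better.

\begin{cori}\label{signs}
If $\rI_*(Y_\#,E_\#)\otimes\Q\neq0$ and $\Sigma_i$ has genus $g_i$, then $\epsilon_{\Sigma_0}\epsilon_{\Sigma_1}=(-1)^{g_0+g_1}$.
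\end{cori}

The proof of Theorem \ref{main} uses the mixed equation of \cite{Lip,DFL:mix}, but it never moves a constraint across the matching line. The constraint $a$ is imposed on a holomorphic disc surrounded by an instanton. We join this disc to the holomorphic part of the domain of $\bN$ by a saddle move on the matching lines, and prove that this move does not change the count of solutions. Section \ref{proof-sec} proves Theorem \ref{main} from four propositions, which are established in Sections \ref{lin-sec}, \ref{nonlin-sec} and \ref{pert-sec}. Theorem \ref{mu-thm} and the corollaries are proved in Section \ref{ext-sec}.

The existence of a ring isomorphism for $S^1\times C$ itself is not new. Dostoglou and Salamon \cite{DS} identified the groups, and Salamon \cite{Sal} compared the products for mapping tori by adiabatic limits. Mu\~noz \cite{Mu1,Mu2} computed both rings over $\Q$, following Donaldson's work in genus two \cite{Don:alg}. He observed that corrections are needed in genus one and two, and we use these computations to evaluate $r_g$. The new point here is the comparison of the modules, for all splittings and by the map $\bN$.

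The map $\Psi$ is modeled on the construction of \cite{PSS}, and the saddle move was suggested by the use of a quilted cylindrical end in \cite{LL}. Recently Wuebben \cite{Wu} proved that the framed version of $\bN$ commutes modulo two with the maps of cobordisms between connected 3-manifolds, and announced integral versions. His degenerations are different from ours, but he too compares mixed moduli spaces by gluing in constant solutions.

\paragraph{Notations.} The symbol $\simeq$ denotes chain homotopy. A connected component $P$ of a configuration space has an index and a topological energy $\cE(P)$. The latter is the Chern--Weil integral plus the symplectic area, corrected by the values of the cylinder functions at the limits, and normalized as in \cite{DFL}. The orientations of the determinant line over $P$ generate an infinite cyclic group $\Lambda(P)$, graded by the index. We use the Koszul rule and co-orient all constraints. Gluing along non-degenerate ends adds indices and energies, and gives associative isomorphisms $\Lambda(P)\otimes\Lambda(P')\cong\Lambda(P\#P')$.

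\section{Floer homology groups}

Fix a component $C$ of $\Sigma$, let $C'$ be the other component, and write $M=\mathcal M(C)$. Until Section \ref{ext-sec} we assume that $g\geq2$.

\subsection{The moduli space $M$}\label{M-sec}

Let $\cG$ be the determinant one gauge group of $F|_C$ modulo $\pm1$. This group is connected, and the flat connections form a principal $\cG$-bundle $\mathcal A_{\rm fl}\to M$. The manifold $M$ is closed and simply connected, has dimension $n=6g-6$, and has torsion free cohomology. The group $\pi_2(M)\cong\Z$ has a generator $s$ of Chern number $2$ and energy $\frac12$. The boundary map $\pi_2(M)\to\pi_1(\cG)$ is an isomorphism. For these facts see \cite{AB} and \cite[\S2.2]{DFL}. The homotopy exact sequence gives:
\begin{equation}\label{Afl}
\mathcal A_{\rm fl}\text{ is connected and simply connected.}
\end{equation}

Our 4-manifolds are built from products of a surface with $C$ or $C'$, and from the pieces $\R\times Y_0$ and $\R\times Y_0'$, where $Y_0\subset Y$ and $Y_0'\subset Y'$ are complements of collars. We always divide by those $\SO(3)$-automorphisms which lift to determinant one transformations over each fiber and over these two pieces. All perturbations are invariant under this group. On $Y_\#$ it is the extension of the determinant one group by the involution $\iota$ of \cite{DFL}; see also \cite[\S5]{KM:unknot}.

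A {\it path} is a component of the configuration space on a cylinder or a strip. On $\R\times Y_\#$ and on $\R\times S^1\times C$, the paths with given limits are classified by their energies, which fill a coset of $\frac12\Z$. The difference $\ind-8\cE$ depends only on the limits, and the determinant lines are orientable. For paths on $\R\times Y_\#$ and for strips we use the coherent orientations of \cite{DFL}.

\subsection{The ring $\bA^*(C)$}\label{A-sec}

Fix a small regular perturbation of the Chern--Simons functional of $S^1\times C$, with the bundle pulled back from $C$. The {\it cap} $\fc$ is the product of $C$ and a plane with a cylindrical end. Form the complex
\[
\textstyle\bigoplus_P\Lambda(P),
\]
where $P$ runs over the components of the spaces of connections on $\fc$ which converge to a critical point. It is graded by the index, and the differential counts instantons of index one on the cylinder. Its cohomology is $\bA^*(C)$. A pair of pants times $C$ defines the product, and the rigid instantons on $\fc$ define the unit.

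Let $W$ be the complement of $\{0\}\times C$ in $\R\times Y_\#$, with a cylindrical end modeled on $S^1\times C$. If a component $w$ on $W$ and a component $P$ on $\fc$ have the same limit on this end, then $P\#w$ is a path on $\R\times Y_\#$. Thus $\Lambda(P)\otimes\Lambda(w)$ has a preferred generator. The components on $W$ are again classified by their limits and energies. Counting the rigid instantons on $W$ defines $m^G_z$ for every cocycle $z$.

We use the following consequences of the gluing theory for instantons \cite{Don:book}.
\begin{itemize}
\item[(G1)] The operators $m^G_z$ make $\rI_*(Y_\#,E_\#)$ a right $\bA^*(C)$-module, and $m^G_1\simeq\mathrm{id}$.
\item[(G2)] For $Y_\#=S^1\times C$, this module is the regular representation, with the degrees that differ by multiples of four identified. In particular, a homogeneous element of $\bA^*(C)$ is determined by its action on this module.
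\item[(G3)] A class $c\in H^k(B\cG;\Z)$ with $k\leq4$ can be evaluated on the $k$-dimensional moduli spaces of $\R\times Y_\#$ and of $\fc$, using a fiber $C$. This defines $\mu(c)$ and an element $D(c)\in\bA^k(C)$, and $\mu(c)\simeq m^G_{D(c)}$.
\end{itemize}
The moduli spaces in (G3) have dimension less than eight, so no bubbling occurs there. By \cite{DS}, the group in (G2) is isomorphic to $H_*(M;\Z)$. Hence
\begin{equation}\label{rank}
\textstyle\bigoplus_{k=0}^3\bA^k(C)\text{ is free, of the same rank as }H^*(M;\Z).
\end{equation}

\subsection{The action of quantum cohomology}\label{QH-sec}

Fix a homogeneous basis of $H^*(M;\Z)$ containing $1$. For each basis element $a$, fix a pseudocycle $V_a\to M$ dual to $a$. All constructions below are made for this basis and extended linearly. The operator $m^S_a$ counts holomorphic strips of index $|a|$, for generic data, whose $M$-component maps a fixed interior point to $V_a$.

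Attaching the sphere $s$, with its complex orientation, gives an isomorphism $\Lambda(P)\to\Lambda(P\#s)$ for every path of strips. It multiplies the coherent orientations by a sign $\epsilon(P)$. Sliding the sphere along a strip shows that $\epsilon(P)=\epsilon(P\#P')=\epsilon(P')$. Thus the sign depends only on a connected component of the space of paths from $L'$ to $L$. The complex $C_S$ is a direct sum over these components. We call an automorphism which acts by $\pm1$ on each summand a {\it sign operator}. Sign operators commute with all $m^S_a$.

We let $q$ act by the sign operator $\epsilon$. The usual argument, in which two marked points collide, shows that $\SI_*(Y_\#,E_\#)$ is a right $QH^*(M)$-module, and $m_1^S\simeq\mathrm{id}$. See \cite{PSS,BC}. The actions for $C$ and $C'$ combine into the action of $QH^*(\mathcal M(\Sigma,F))$ by the quantum K\"unneth formula \cite[Chapter 11]{MS}.

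\section{Proof of the Main Theorem}\label{proof-sec}

\subsection{Seamed surfaces}

A {\it seamed surface} is an oriented Riemannian surface $R=R_-\cup_\gamma R_+$, where the 1-manifold $\gamma$ has a neighborhood with a product metric. The components of $\gamma$ are the {\it seams}, or matching lines. A {\it mixed pair} on $R$ consists of a connection $A$ on $R_-\times C$ and a map $u:R_+\to M$, such that over every point of $\gamma$ the restriction of $A$ to the fiber is flat and represents the value of $u$. The mixed equation is
\[
F_A^+=0,\qquad\overline\partial_Ju=0,
\]
where $J$ is the standard complex structure $J_*$ near the seams. The equation is called {\it unperturbed} if $J=J_*$ everywhere and no further terms are added. A flat connection $\theta$ on $C$ determines a {\it constant pair}, also denoted by $\theta$.

The map $\bN$ counts the rigid solutions on the special quintuple of \cite[\S3.1]{DFL}, which we call $\fq$. Its base is a planar region $U=U_-\cup U_+$, divided by one line. The connection lives on
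\[
(\R\times Y_0)\cup(U_-\times\Sigma)\cup(\R\times-Y_0'),
\]
and the map goes from $U_+$ to $M\times\mathcal M(C')$, with boundary values in $L$ and $L'$. There is a gauge theoretic end, a symplectic end, and two mixed ends. Over the interior of $U_-$ and near the seam, the equations for $C$ and $C'$ are independent. In this region we may therefore change the seamed surface for $C$ alone.

Choose a disc in the interior of $U_-$, called the {\it island}, and transfer it from $R_-$ to $R_+$. Join the island to $U_+$ by an arc in $U_-$, and let $K^-$ be a disc neighborhood of this arc. Two seams cut $K^-$ into three pieces, and the middle one belongs to $R_-$. Let $K^+$ be the seamed disc with the same boundary in which the four endpoints are joined in the other way (Figure \ref{fig}).

\begin{figure}[ht]
\centering
\begin{tikzpicture}[thick]
\filldraw[fill=gray!35] (45:1) arc (45:135:1) to[out=-45,in=45] (225:1) arc (225:315:1) to[out=135,in=225] (45:1);
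\draw (0,0) circle (1); \node at (0,-1.35) {$K^-$};
\begin{scope}[xshift=4cm]
\filldraw[fill=gray!35] (45:1) arc (45:135:1) to[out=-45,in=225] (45:1);
\filldraw[fill=gray!35] (225:1) arc (225:315:1) to[out=135,in=45] (225:1);
\draw (0,0) circle (1); \node at (0,-1.35) {$K^+$};
\end{scope}
\end{tikzpicture}
\caption{The saddle move. The region $R_-$ is shaded. The island is on the left of each disc, and $U_+$ is on the right.}
\label{fig}
\end{figure}

Make the metrics cylindrical near $\partial K^\pm$, which is a circle divided into four arcs. Define seamed surfaces
\[
K_T^\pm=([0,T]\times S^1)\cup K^\pm,\qquad K_\infty=[0,\infty)\times S^1 .
\]
The first coordinate is denoted by $t$, and we set $t=T$ on $K^\pm$. By a {\it domain} we mean one of the following.
\begin{itemize}
\item The special quintuple $\fq$.
\item The domains $\fq^-_T$, $\fq^+_T$ and $\fq_\infty$, obtained from $\fq$ with its island by replacing $K^-$ with $K^-_T$, $K^+_T$ and $K_\infty$.
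\item The domain $\fd$: a plane with a cylindrical end, in which $R_+$ is a disc.
\item The domain $\fs$: a sphere, in which $R_+$ is a disc.
\end{itemize}
In $\fq^+_T$ the island has merged with $U_+$. Hence $\fq^+_T$ differs from $\fq$ only by a diffeomorphism and a compactly supported change of metric. Each domain carries a marked point $p$ in the interior of $R_+$. For $\fq_T^\pm$ and $\fq_\infty$, it lies in the part of the island outside $K^-$.

The mixed ends and the end $K_\infty$ are called {\it free}, and the other ends are called {\it non-degenerate}. Let $\bB(\fr)$ be the space of gauge equivalence classes of mixed pairs on a domain $\fr$. We use the Sobolev norms $L^2_l$ and the asymptotic conditions of \cite[\S3.2]{DFL}, with $l\geq4$. On $K_\infty$, we require convergence to an unspecified constant pair in the $L^2_l$ norm with weight $e^{\delta t}$, for a small $\delta>0$. The {\it mixed operator} $\cD_x$ of a pair $x=(A,u)$ is the linearized equation together with $d_A^*$. It acts on the variations $\xi=(\zeta,\nu)$ which satisfy the linearized matching and boundary conditions, and for which the normal component of $\zeta$ vanishes over the seams.

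\begin{prop}\label{linear}
\begin{itemize}
\item[(i)] On every domain the mixed operators are Fredholm, and their determinant lines are orientable.
\item[(ii)] Fix the limits on the non-degenerate ends. Then the components of $\bB(\fr)$ are classified by their energies, these fill a coset of $\frac12\Z$, and $\ind-8\cE$ is constant.
\item[(iii)] Components on $\fd$ and on $\fc$ with the same limit and energy have the same index. On $\fs$ the index is $n+8\cE$, and the constant pairs are regular solutions of the unperturbed equation.
\item[(iv)] Closing off the end $K_\infty$ by a constant pair gives a bijection $P\mapsto P^\pm$ from the components on $\fq_\infty$ to those on $\fq^\pm_T$, which preserves energy and index. There are isomorphisms $\Lambda(P)\cong\Lambda(P^\pm)$, which commute with gluing paths to the non-degenerate ends and with attaching spheres at $p$.
\end{itemize}
\end{prop}

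\subsection{Moduli spaces}

We take $J$ to be a fixed generic compatible almost complex structure $J_0$ on $M$ near $p$. If $p\in U_+$, we take the product of $J_0$ and a structure on $\mathcal M(C')$. Let $Z_0\subset M$ be the limit set of the pseudocycle $V_a$. For $k\geq1$, let $Z_k$ consist of the closure of the image of $V_a$, together with all points joined to this closure by a connected union of $J_0$-holomorphic spheres of total energy at most $k/2$.

The mixed equation is perturbed by holonomy terms and inhomogeneous terms, with compact support away from the seams. On $K^\pm_T$ and $K_\infty$ it remains unperturbed. For a component $P$, let $\bM_a(P)$ be the fiber product of the space of solutions in $P$ with $V_a$, formed using $u(p)$. Its expected dimension is $\ind(P)-|a|$.

\begin{definition}\label{regular}
The data on a domain are {\it regular} if the following hold for every basis element $a$.
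\begin{itemize}
\item[(i)] The spaces $\bM_a(P)$ of expected dimension at most one are cut out transversely.
\item[(ii)] For $k\geq0$, no solution of index at most $|a|+1-4k$ has $u(p)\in Z_k$.
\end{itemize}
Regularity of a one-parameter family is defined in the same way, with all indices increased by one.
\end{definition}

In a one-parameter family we allow the metric, the almost complex structures, the perturbations and the point $p$ to vary. We also allow the family to end in a {\it degeneration}: either necks modeled on $Y_\#$ or $S^1\times C$ are stretched, or $p$ goes to infinity along the symplectic end. The limiting pieces are required to have regular data.

\begin{prop}\label{trans}
There are regular data with arbitrarily small perturbations, and a family with regular ends can be made regular without changing its ends. The same perturbation can be chosen to be regular for $\fq_\infty$ and for all $\fq^\pm_T$ with $T$ a positive integer.
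\end{prop}

\begin{prop}\label{compact}
For regular data or a regular family, the zero-dimensional spaces $\bM_a(P)$ are finite. The one-dimensional spaces have compactifications which are 1-manifolds. The boundary points are the rigid solutions with one trajectory of index one attached at a non-degenerate end and, for a family, the rigid solutions at its two ends. At a degeneration, the latter are tuples of rigid solutions on the pieces.
\end{prop}

The next proposition is the main new analytical ingredient.

\begin{prop}\label{saddle}
Fix regular data on $\fq_\infty$, and use the same data on $\fq_T^\pm$. If $T$ is large and $\ind(P)=|a|$, then there are bijections
\[
\bM_a(P^-)\cong\bM_a(P)\cong\bM_a(P^+),
\]
which preserve signs under the isomorphisms of Proposition \ref{linear}(iv).
\end{prop}

Let $\fr$ be $\fq$, $\fq^\pm_T$ or $\fq_\infty$. A {\it coherent orientation} of $\fr$ is a choice of generator for each $\Lambda(P)$ which is compatible with gluing paths to both non-degenerate ends. The orientation of $\fq$ in \cite[\S4.7]{DFL} is coherent. Given a coherent orientation, the zero-dimensional spaces $\bM_a(P)$ define a chain map
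\[
\bN_a(\fr):C_G\to C_S,
\]
and regular families give chain homotopies.

Two coherent orientations of $\fr$ differ by a sign operator. Indeed, by Proposition \ref{linear}(ii), any two components with the same limit on the symplectic end differ by a path on the gauge theoretic end. So the ratio of the two orientations depends only on that limit, and it does not change when a strip is attached.

\subsection{The isomorphism $\Psi$}\label{Psi-sec}

Identify each component on $\fd$ with the component on $\fc$ which has the same limit and energy. Any two components on $\fc$ differ by a unique path. Therefore an isomorphism between the groups $\Lambda$ of one corresponding pair extends uniquely to all pairs, compatibly with gluing paths. This involves the choice of one sign, which is made below.

The zero-dimensional spaces $\bM_a(P)$ on $\fd$ now define a cochain $\Psi(a)$ in the complex of Subsection \ref{A-sec}. It has degree $|a|$ by Proposition \ref{linear}(iii), and it is a cocycle by Proposition \ref{compact}. Attaching the sphere $s$ at $p$ commutes with gluing paths. It thus defines a chain automorphism $\mathsf U$ of degree four. We set
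\[
\Psi(aq^j)=\mathsf U^j\Psi(a).
\]

\begin{prop}\label{key}
For every splitting, $\epsilon$ is a single sign $\epsilon_C$, and there is a sign operator $S$ such that
\[
\bN\circ m^G_{\Psi(a)}\simeq S\circ m^S_a\circ\bN\qquad\text{for all }a\in QH^*(M).
\]
\end{prop}

\begin{proof}
Fix an integer $T$ for which Proposition \ref{saddle} holds for all basis elements $a$.

The domain $\fq^-_T$ has a degeneration with pieces $\fd$, $W$ and $\fq$. One neck surrounds the island. The other is a copy of $Y_\#$ which separates the island and the gauge theoretic end from the remaining seam. Every component on $\fq^-_T$ is glued from a triple $(P,w,Q)$ of components on these pieces. We orient it using the preferred generators of $\Lambda(P)\otimes\Lambda(w)$ and $\Lambda(Q)$. Since components are classified by their limits and energies, two triples with the same result differ by moving paths across the necks. This does not change the product orientation. We obtain a coherent orientation of $\fq^-_T$, and Proposition \ref{compact} gives
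\begin{equation}\label{minus}
\bN_a(\fq^-_T)\simeq\bN\circ m^G_{\Psi(a)} .
\end{equation}

Next, deform $\fq^+_T$ to $\fq$, and send $p$ to infinity along the symplectic end. With the coherent orientation induced from $\fq$, we have
\begin{equation}\label{plus}
\bN_a(\fq^+_T)\simeq m^S_a\circ\bN .
\end{equation}
By Proposition \ref{linear}(iv), the orientations of $\fq^-_T$ and $\fq^+_T$ induce two coherent orientations of $\fq_\infty$. They differ by a sign operator $S$, and Proposition \ref{saddle} gives $\bN_a(\fq^-_T)=S\circ\bN_a(\fq^+_T)$. Together with \eqref{minus} and \eqref{plus}, this proves the formula for $a\in H^*(M;\Z)$.

It remains to compare $\mathsf U$ and $q$. On $\fq^+_T$, attaching $s$ at $p$ multiplies the orientation by the value of $\epsilon$ at the limit on the symplectic end, since we may slide the sphere to that end. By Proposition \ref{linear}(iv) the same is true on $\fq^-_T$, because $S$ takes the same value before and after the sphere is attached. On the other hand, on $\fq^-_T$ this sign is the one by which $\mathsf U$ changes the preferred generator of $\Lambda(P)\otimes\Lambda(w)$. It does not depend on $Q$. Any pair $(P,w)$ can be completed by a component $Q$ with any prescribed limit on the symplectic end. Hence both signs are equal to one constant $\epsilon_C$, and $m^G_{\mathsf Uz}=\epsilon_C\,m^G_z$.
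\end{proof}

The case $c=1$ of the following lemma will show that $\Psi$ is bijective. The other cases are used in Section \ref{ext-sec}.

\begin{lemma}\label{sphere}
There is a homomorphism $\tau:\bA^n(C)\to\Z$ with the following property. Let $a\in H^*(M;\Z)$ and $c\in H^k(B\cG;\Z)$, where $k\leq4$ and $|a|+k=n+4j$. Then
\[
\tau\big(\Psi(aq^{-j})\,D(c)\big)=\begin{cases}\int_Ma\cup c&\text{if }j=0,\\0&\text{if }j<0.\end{cases}
\]
\end{lemma}

\begin{proof}
Let $\bar\fc$ be the cap whose end can be glued to that of $\fc$, producing $S^2\times C$. Define $\tau$ by counting the rigid instantons on $\bar\fc$. The signs are fixed by an orientation of the component of energy zero on $S^2\times C$. By the gluing theorem, $z\mapsto\tau(zD(c))$ is given by the moduli spaces on $\bar\fc$ cut down by $c$.

Gluing $\fd$ to $\bar\fc$ produces $\fs$. The number in question counts broken solutions for this degeneration, cut down by $a$ and $c$. They have index $n+4j$, and hence energy $j/2\leq0$. Their product orientations are unchanged when a path is moved across the neck. So they come from one orientation of the corresponding component on $\fs$, which does not depend on $a$ or $c$.

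Now shorten the neck, turn off the perturbations, and deform $J$ to $J_*$. We may take all perturbations to be small. Then the solutions with $\cE\leq0$ have small analytical energy throughout this family. In particular there is no bubbling, and their restrictions to the fibers are close to flat connections and thus irreducible. The cut down moduli spaces therefore form a compact cobordism. The unperturbed equation has no solution of negative energy. Its solutions of energy zero are the constant pairs, which form a regular copy of $M$ by Proposition \ref{linear}(iii). The lemma follows, after changing the sign of $\tau$ if necessary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for $g\geq2$]
First apply Proposition \ref{key} to $S^1\times C$, split into two products. The Lagrangians are small perturbations of the diagonal. They are connected and $M$ is simply connected, so the space of paths between them is connected and $S=\pm1$. Fix the sign in the definition of $\Psi$ so that $S=1$ for this splitting.

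On the Floer homology of $S^1\times C$, the element $\Psi(a)$ now acts by $\bN^{-1}m^S_a\bN$. Hence $\Psi(a)\Psi(b)$ and $\Psi(a*b)$ act in the same way, and so do $\Psi(1)$ and $1$. By (G2), $\Psi$ is a unital ring homomorphism.

For an arbitrary splitting, Proposition \ref{key} with $a=1$ now gives $\bN\simeq S\circ\bN$. Therefore
\[
\bN\circ m^G_{\Psi(a)}\simeq m^S_a\circ S\circ\bN\simeq m^S_a\circ\bN .
\]

By Lemma \ref{sphere} with $c=1$, the map $\tau\circ\Psi:QH^n(M)\to\Z$ takes the coefficient of the top class. Gromov--Witten invariants of positive degree vanish when one input is the unit. It follows that the pairing
\begin{equation}\label{pairing}
QH^{n-k}(M)\times QH^k(M)\to\Z,\qquad(a,b)\mapsto\tau(\Psi(a)\Psi(b))=\tau\Psi(a*b)
\end{equation}
is the coefficient of $q^0$ in $\int_Ma\cup b$. By Poincar\'e duality it is unimodular. Thus $\Psi$ is split injective in every degree, and it is bijective by \eqref{rank}.

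The statement for other coefficient rings follows by tensoring the chain homotopies, since $H^*(M;\Z)$ is free.
\end{proof}

\section{Linear analysis}\label{lin-sec}

In this section we prove Proposition \ref{linear}. We use the elliptic theory of \cite[Theorem 5]{DFL:mix}: if a variation $\xi$ is locally in $L^2_1$ and $\cD_x\xi$ is locally in $L^2_{l-1}$, then $\xi$ is locally in $L^2_l$ up to the seams, and
\begin{equation}\label{elliptic}
\|\xi\|_{L^2_l}\leq c\,(\|\cD_x\xi\|_{L^2_{l-1}}+\|\xi\|_{L^2}),
\end{equation}
where the norms on the right are taken over a slightly larger region. This statement is local over the base, so it applies to any seamed surface.

\subsection{The configuration spaces}

\begin{lemma}\label{topology}
Let $x$ be a mixed pair on a domain $\fr\neq\fs$. Consider the map which glues a connection on the cylinder to the gauge theoretic end of $x$. Its target is the part of $\bB(\fr)$ with the same limit as $x$ on the symplectic end, if there is such an end. This map is bijective on $\pi_0$ and surjective on $\pi_1$. The same holds for $\fs$ if the cylinder is inserted between a fixed pair on $\fd$ and a fixed connection on $\bar\fc$.
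\end{lemma}

\begin{proof}
For $\fq$, this is the mixed shifting lemma and its family version \cite[\S4.4]{DFL}.

A connection on $R_-\times C$ is a family of connections on $C$ together with its components along $R_-$, and the latter form an affine space. Realize $B\cG$ as the homotopy quotient of the space of all connections on $C$. It contains the homotopy quotient of $\mathcal A_{\rm fl}$, which is equivalent to $M$. Up to weak homotopy equivalence, mixed pairs on $R$ modulo gauge are therefore maps
\[
(R,R_+)\to(B\cG,M).
\]
This description applies to the part of each domain that we have modified. It has two consequences.

First, the weak homotopy type is unchanged if $R_+$ is replaced by a deformation retract, or if the end $K_\infty$ is compactified by a point which is added to $R_+$. For $\fq^+_T$, and for the compactified $\fq_\infty$, the set $R_+$ retracts to $U_+$. So both configuration spaces are equivalent to $\bB(\fq)$.

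Second, deleting an isolated point from $R_+$ gives a map whose homotopy fibers are those of $M\to B\cG$, namely $\mathcal A_{\rm fl}$. By \eqref{Afl}, such a map is bijective on $\pi_0$ and $\pi_1$. Contracting a disc of $R_+$ and deleting the resulting point gives maps with this property
\[
\bB(\fq_T^-)\to\bB(\fq),\qquad\bB(\fd)\to\bB(\fc),\qquad\bB(\fs)\to\mathrm{Map}(S^2,B\cG).
\]
All these maps preserve energy and commute with gluing.

It remains to treat maps from a disc, with fixed boundary value, and maps from a sphere to $B\cG$. The space $B\cG$ is simply connected. So a map or a loop of maps can be made constant near the center of the disc, or near the two poles of the sphere, and it then comes from the cylinder. In all cases, injectivity on $\pi_0$ holds because paths are distinguished by their limits and energies.
\end{proof}

\subsection{The mixed operator of a constant pair}

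Let $\theta$ be a flat connection on $C$, and let $H$ be the space of $\theta$-harmonic 1-forms. We regard the elements of $H$ as constant variations of the pair $\theta$. Let $\widehat K^\pm=((-\infty,0]\times S^1)\cup K^\pm$, with $t=0$ on $K^\pm$. In the next lemma the equation is unperturbed, and on the non-compact surfaces the norms have the weight $e^{\delta t}$. On $\widehat K^\pm$ this weight allows slow growth.

\begin{lemma}\label{constant}
The following hold for all $\theta$ if $\delta>0$ is small enough. On the cylinder $\R\times S^1$ with four seams, $\cD_\theta$ is invertible. On $\widehat K^\pm$, on $\fs$, and on the sphere with $R_+=\emptyset$, it is surjective with kernel $H$.
\end{lemma}

\begin{proof}
Since $\theta$ is irreducible, its Laplacian $\Delta_C$ on sections of $F$ is positive. The lowest eigenvalue has a lower bound $\lambda_1>0$ independent of $\theta$. By the Hodge decomposition on the fibers, we can write
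\begin{equation}\label{hodge}
\zeta=h+d_\theta f_1+*d_\theta f_2+\phi .
\end{equation}
Here $h$ is a function from $R_-$ to $H$, while $f_1$ and $f_2$ are functions and $\phi$ is a 1-form on $R_-$, all three with values in $\Omega^0(C,F)$. If $\mathbf n$ is the normal to the seams, the conditions along the seams are
\[
h=\nu,\qquad f_2=0,\qquad\phi(\mathbf n)=0 .
\]
The operator splits into two summands. The functions $h$ and $\nu$ form a single function $R\to H$, continuous across the seams, and the first summand is the operator $\overline\partial$ on such functions. Put $\omega=\phi-d_Rf_1$. Up to constant factors, the second summand is
\begin{equation}\label{massive}
(f_1,f_2,\omega)\mapsto\big(\omega-*d_Rf_2,\ \ *d_R\omega-\Delta_Cf_2,\ \ d_R^*\omega+(\Delta_R+\Delta_C)f_1\big).
\end{equation}
The assertions of the lemma are classical for $\overline\partial$ on $L^2_1$, and they hold for $L^2_l$ by the regularity statement in \eqref{elliptic}. It remains to show that \eqref{massive} is invertible. We may take $\delta=0$, since a small weight changes the operator by a term of small norm.

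Suppose that $h=0$, and let $d$ be the exterior derivative coupled to the flat connection $\theta$. The restriction of $\zeta$ to $\gamma\times C$ is $df_1+\omega$, and there $\omega$ is a multiple of the length element of $\gamma$. Hence $\tr(\omega\wedge d\omega)=0$ on $\gamma\times C$, and Stokes' theorem gives
\[
\int_{R_-\times C}\tr(d\zeta\wedge d\zeta)=\int_{\gamma\times C}\tr(df_1\wedge d\omega)=0 .
\]
Thus $\|d\zeta\|^2=2\|d^+\zeta\|^2$. The operator $d+d^*$ is the sum of two anticommuting operators, one along $R$ and one along $C$. The first is symmetric on forms with vanishing normal component, and the second preserves this condition. The cross term therefore vanishes, and
\[
2\|d^+\zeta\|^2+\|d^*\zeta\|^2=\|(d+d^*)\zeta\|^2\geq\lambda_1\|\zeta\|^2 .
\]
Together with \eqref{elliptic}, this shows that \eqref{massive} is injective and has closed range.

Finally, let $(e_1,e_2,e_3)$ be a smooth compactly supported element of the target, with values in the eigenspace $\Delta_C=\lambda$. Solve the Dirichlet problem
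\[
(\Delta_R+\lambda)f_2=*d_Re_1-e_2,\qquad f_2|_\gamma=0,
\]
and put $\omega=*d_Rf_2+e_1$. Then solve the Neumann problem
\[
(\Delta_R+\lambda)f_1=e_3-d_R^*\omega,\qquad\partial_{\mathbf n}f_1=-\omega(\mathbf n).
\]
Both problems are solvable because $\lambda>0$, and the result is a preimage of $(e_1,e_2,e_3)$. So the range is dense.
\end{proof}

\subsection{Linear gluing}\label{lin-glue-sec}

Let $x^0$ be a smooth pair on $\fq_\infty$ which equals $\theta$ for $t\geq T_0$. It extends by $\theta$ to a pair on $\fq^\pm_T$ for every $T>T_0$. Let $\chi$ be a cutoff function which vanishes outside $\{t\geq T_0\}$ and equals $1$ for $t\geq T_0+1$. Write each variation of $x^0$ as
\[
\xi=\chi h+\xi',\qquad h\in H .
\]
On $\fq_\infty$, we take $h$ to be the limit of $\xi$. On $\fq^\pm_T$, we take $h=\nu(p_*)$, where $p_*$ is a fixed interior point of $K^\pm\cap R_+$. Define
\begin{equation}\label{norm}
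\|\xi\|=|h|+\|\xi'\|_{L^2_{l,\delta}} .
\end{equation}
Here the weight is $e^{\delta(t-T_0)}$ on $\{t\geq T_0\}$, and elsewhere we use the norm of \cite[\S4.1]{DFL}. The target of the mixed operator has the $L^2_{l-1}$ norm with the same weight.

\begin{lemma}\label{lin-glue}
Let $\cD$ be a bounded modification of $\cD_{x^0}$ which involves only the complement of $\{t\geq T_1\}$, for some $T_1$. Finite dimensional summands may be added to its domain and target. Let $\cD_T$ be the corresponding operator on $\fq^\pm_T$. If $\cD$ is invertible, then $\cD_T$ is invertible for large $T$, and
\[
\|\cD_T^{-1}\|\leq c\,(1+\|\cD^{-1}\|)
\]
with $c$ independent of $\cD$, $T_1$ and $T$.
\end{lemma}

\begin{proof}
Treat $h$ and $\xi'=(\zeta',\nu')$ as independent variables, and add the component $e^{\delta(T-T_0)}\nu'(p_*)$ to $\cD_T$. It suffices to invert this operator. Since $\cD_\theta h=0$, the variable $h$ only affects a fixed part of the domain. After multiplication by the weight, the operator is therefore glued from $\cD$ and from the operator
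\[
\xi'\mapsto(\cD_\theta\xi',\nu'(p_*))
\]
on $\widehat K^\pm$. The latter is invertible by Lemma \ref{constant}. Let $Q_1$ and $Q_2$ be the two inverses.

Choose functions $\rho_1$ and $\rho_2$ of $t$ with $\rho_1^2+\rho_2^2=1$, such that $\rho_1=1$ for $t\leq T/3$, $\rho_2=1$ for $t\geq2T/3$, and the derivatives are $O(1/T)$. Multiplication by $\rho_i$ preserves the conditions along the seams, and its commutator with the operator has norm $O(1/T)$. Hence $\rho_1Q_1\rho_1+\rho_2Q_2\rho_2$ is both a left and a right inverse up to errors of norm $O(1/T)$. The lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{linear}}

The Fredholm property follows from \eqref{elliptic} and the invertibility of the model operators on the ends. For the ends of $\fq$ this is proved in \cite[\S4.2]{DFL}, and an end modeled on $S^1\times C$ is non-degenerate. For $K_\infty$ it is Lemma \ref{constant}; letting the limit vary only adds the finite dimensional space $H$ to the domain.

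By Lemma \ref{topology}, every component and every loop of pairs is obtained by gluing connections on a cylinder to a fixed configuration. So orientability and part (ii) follow from the corresponding facts for the cylinder in Subsection \ref{M-sec}.

By Lemma \ref{constant}, constant pairs are regular and have index $n$, both on $\fs$ and on $S^2\times C$. Together with (ii), this gives the claims about $\fs$. Given components on $\fd$ and $\fc$ with the same limit and energy, glue both to a component on $\bar\fc$ which makes the total energy zero. Both sums have index $n$, and (iii) follows.

In (iv), closing off preserves the energy, so it is a bijection on components by (ii). Any compact family of pairs on $\fq_\infty$ can be deformed to pairs which are constant for large $t$. Their mixed operators become invertible, locally in the family, after adding finite dimensional spaces to the domain and target. Lemma \ref{lin-glue} shows that the same additions make the glued operators invertible. Thus the indices agree and the determinant lines are identified. These identifications commute with gluing operations performed in other parts of the domain. \qed

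\section{Non-linear analysis}\label{nonlin-sec}

\subsection{Regularity and local compactness}

The following theorem collects Theorems 1--4 of \cite{DFL:mix}, in the perturbed form given in \cite[\S5.1]{DFL}. Its proof is local. It applies to our domains because the equation is unperturbed near the seams.

\begin{theorem}\label{GU}
Solutions of the mixed equation are smooth in a suitable gauge. A sequence of solutions with bounded analytical energy has a subsequence which converges modulo gauge to a solution, on compact sets which avoid finitely many points and finitely many fibers over the seams. Each exceptional point or fiber absorbs at least a fixed amount $\hbar>0$ of energy. The connections converge in $L^r_1$ for all finite $r$, and the maps converge smoothly. If there are no exceptional points or fibers, the convergence is smooth on all compact sets.
\end{theorem}

\subsection{Exponential decay}

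The argument below adapts \cite[\S\S5.2--5.3]{DFL} to a circle with four seams. For the gluing theorem it is important that the decay continues all the way to the disc $K^\pm$.

\begin{lemma}\label{decay}
There are positive constants $e_0$, $\delta_0$ and $c_k$, independent of $T$, with the following property. Let $y$ be a solution on $K^\pm_T$ with $T\geq 3$, or on $K_\infty$, whose energy is less than $e_0$. Then there is a constant pair $\theta$ such that, in a suitable gauge,
\[
|\nabla^k(y-\theta)|\leq c_ke^{-\delta_0t}\qquad\text{for }t\geq2\text{ and }k\geq0 .
\]
\end{lemma}

\begin{proof}
Write $y=(A,u)$. Apply Theorem \ref{GU} to bands of fixed length and to a neighborhood of $K^\pm$. If $e_0$ is small, there is no bubbling. So all derivatives of $y$ are uniformly bounded on $\{t\geq1\}$ in suitable local gauges. Moreover, $F_A$ and $du$ tend to zero uniformly there as $e_0\to0$.

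Consider the circle with a given coordinate $t\geq1$. Over its two arcs in $R_-$, put $A$ in a gauge with no component along the arcs. Lift $u$ horizontally to $\mathcal A_{\rm fl}$ over the other two arcs. By the matching condition, the four pieces glue to a connection $B_t$ of class $L^2_1$ on $S^1\times C$. The square of the $L^2$ norm of its curvature is the sum of the corresponding quantities for the restrictions of $F_A$ and $du$ to the slice.

The flat connections on $S^1\times C$ form a copy of $M$. They are Morse--Bott critical points, because $H^1(S^1\times C;\theta)=H^1(C;\theta)$. Hence, if $\|F_B\|_{L^2}$ is small, the Chern--Simons functional has a real lift with
\[
|CS(B)|\leq\kappa\|F_B\|^2_{L^2}
\]
for a fixed $\kappa$; compare \cite[\S5.2]{DFL}.

Let $\cE(t)$ be the topological energy of $y$ beyond the given circle. The symplectic area of $u$ is the Chern--Weil integral of a lift. Therefore $\cE(t)$ equals $CS(B_t)$ up to sign and modulo $\frac12\Z$. On $K^\pm_T$ this holds because the circle bounds a disc. On $K_\infty$ it holds because $CS(B_{t'})\to0$ as $t'\to\infty$. Both numbers are small, so $\cE(t)=|CS(B_t)|$. The mixed equation gives $\cE'(t)=-\frac1{4\pi^2}\|F_{B_t}\|^2_{L^2}$. Thus
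\[
\cE(t)\leq-4\pi^2\kappa\,\cE'(t)\qquad(1\leq t\leq T),
\]
and $\cE(t)$ decays exponentially at a uniform rate. Interpolating between this $L^2$ bound and the uniform bounds on the derivatives, we find that all covariant derivatives of $F_A$ and $du$ are $O(e^{-\delta_0t})$, including on $K^\pm$.

Let $\theta$ represent $u(p_*)$, or the limit of $u$ in the case of $K_\infty$. Each component of $R_-$ in our region is contractible. Use a radial gauge over $K^\pm$ and a temporal gauge over the cylinder. Integrating the bounds on $F_A$ and $du$, starting from $K^\pm$ or from infinity, gives the estimate. The same $\theta$ serves for all components of $R_\pm$ by the matching condition.
\end{proof}

We fix $\delta<\delta_0$ as in Lemma \ref{constant}. Then every solution of finite energy on $\fq_\infty$ belongs to $\bB(\fq_\infty)$.

\subsection{Compactness}\label{comp-sec}

\begin{proof}[Proof of Proposition \ref{compact}]
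Consider a sequence in $\bM_a(P)$, where $\ind(P)=|a|+d$ and $d\leq1$. The perturbation terms are bounded, so the analytical energies are bounded. Apply Theorem \ref{GU}, together with the usual compactness theorems on the non-degenerate ends. A subsequence converges weakly to a solution $x$ with chains of non-constant trajectories attached. Each of these trajectories has index at least one.

The perturbation terms converge in $L^2$ on compact sets. Hence the topological energy lost at any bubble or along any free end is non-negative. Gluing the trajectories to $x$ gives a pair with the same limits as $P$. By Proposition \ref{linear}(ii), the total loss is $k/2$ for an integer $k\geq0$, and
\begin{equation}\label{count}
\ind(\cD_x)+\sum\ind(\text{trajectories})=|a|+d-4k .
\end{equation}
Suppose that $k\geq1$. Gromov convergence near $p$ shows that the map of $x$ sends $p$ into $Z_k$. By \eqref{count}, this contradicts Definition \ref{regular}(ii). So $k=0$, and there is no bubbling. The same condition excludes $Z_0$, so $x$ satisfies the constraint $V_a$. Definition \ref{regular}(i) then gives $\ind(\cD_x)\geq|a|$. By \eqref{count}, there is no trajectory if $d=0$, and at most one if $d=1$.

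Since no energy is lost, the energy far out on the free ends is uniformly small. Uniform exponential decay and dominated convergence then give convergence in the weighted norms. The decay is Lemma \ref{decay} for $K_\infty$, and \cite[\S5.3]{DFL} for the mixed ends.

The same count applies to families. At a degeneration, $x$ is the piece which contains $p$, and the other pieces have non-negative index by regularity. Conversely, every broken solution in the statement is the limit of exactly one end. The necks involved contain no seams, so this is the ordinary gluing theorem for instantons or strips, as in \cite[\S5.4]{DFL}.
\end{proof}

\subsection{Proof of Proposition \ref{saddle}}

Fix one of the signs $\pm$. The set $\bM_a(P)$ is finite by Proposition \ref{compact}.

\paragraph{Step 1: limits.} Let $T_i\to\infty$, and let $y_i\in\bM_a(P^\pm)$ be solutions on $\fq^\pm_{T_i}$. A subsequence converges weakly to a solution $x$ on $\fq_\infty$, with trajectories attached. By parts (ii) and (iv) of Proposition \ref{linear}, the total loss of energy is $k/2$ for some integer $k\geq0$, and \eqref{count} holds with $d=0$. This loss includes any energy which escapes along the cylinder or remains in $K^\pm$. As in Subsection \ref{comp-sec}, we conclude that $k=0$, that there are no trajectories, and that $x\in\bM_a(P)$. In particular, for a fixed large $t_0$ and all large $i$, Lemma \ref{decay} applies to $y_i$ on $\{t\geq t_0\}$.

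It remains to show that for each $x\in\bM_a(P)$ and all large $T$, exactly one solution on $\fq_T^\pm$ is close to $x$ in this sense.

\paragraph{Step 2: charts.} Let $\theta$ be the limit of $x$ on $K_\infty$. We use the charts of \cite[\S4.1]{DFL}. They are defined fiber by fiber over the base, and they turn the matching condition into its linearization. Let $\sigma(h)\in\mathcal A_{\rm fl}$ be the endpoint of the horizontal lift, starting at $\theta$, of the geodesic with initial vector $h\in H$. In the notation of \eqref{hodge}, the chart at the constant pair $\theta$ is
\begin{equation}\label{chart}
(\zeta,\nu)\mapsto\big(\exp(f_1)^*\sigma(h)+*d_\theta f_2+\phi,\ \ [\sigma(\nu)]\big),
\end{equation}
where $\exp(f_1)$ acts on each fiber separately. This map is smooth on small balls in $L^2_l$, and it takes constant variations to constant pairs.

Cut off $x$ in the chart \eqref{chart}, obtaining a pair $x^0=(A^0,u^0)$ which equals $\theta$ for $t\geq T_0$. For $T\leq\infty$, let $\Phi_T$ be the chart centered at $x^0$, given by \eqref{chart} on $\{t\geq T_0\}$. Define
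\[
\cF_T(\xi)=\big(\text{the mixed equation evaluated at }\Phi_T(\xi),\ \ d^*_{A^0}\zeta\big).
\]
We include the constraint at $p$ in $\cF_T$, by adding a chart of $V_a$ to the domain and a chart of $M$ to the target. We claim that the following hold in the norm \eqref{norm}, on a ball whose radius is independent of $T$ and of large $T_0$.
\begin{itemize}
\item[(a)] The second derivative of $\cF_T$ is uniformly bounded.
\item[(b)] Every pair in the ball can be put in the gauge where $d_{A^0}^*\zeta=0$ and $\zeta$ has no normal component over the seams. The size of the gauge transformation is bounded by a uniform multiple of the initial error in these two conditions.
\end{itemize}

Outside $\{t\geq T_0+1\}$, claim (a) follows from the smoothness of the charts, since the pairs $x^0$ have uniformly bounded derivatives. On each unit band in $\{t\geq T_0+1\}$, and on $K^\pm$, the map $\cF_T$ is a fixed smooth function $G(h,\xi')$. Constant pairs are solutions, so $G(h,0)=0$. Hence the second derivative of $G$, evaluated on $(h_1,\xi_1')$ and $(h_2,\xi_2')$, is bounded in the local norms by a multiple of
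\[
|h_1|\,|h_2|\,\|\xi'\|+|h_1|\,\|\xi_2'\|+|h_2|\,\|\xi_1'\|+\|\xi_1'\|\,\|\xi_2'\| .
\]
Every term has a factor which can absorb the weight, and the weight is at least one. Summing over the bands proves (a).

For (b), the relevant linear operator is the Neumann problem for $d_{A^0}^*d_{A^0}$. The connection $A^0$ is irreducible on the fixed part of the domain, and on the remaining fibers it is close to $\theta$. Thus $\|f\|_{L^2}\leq c\|d_{A^0}f\|_{L^2}$ with a uniform constant. The terms produced by the new weight are supported in $\{t\geq T_0\}$, where they are absorbed by the fiberwise bound $\Delta_C\geq\lambda_1$ if $\delta$ is small. So the Neumann problem has a uniformly bounded inverse. The non-linear terms are estimated as in (a), and the inverse function theorem gives (b).

\paragraph{Step 3: existence.} The distance from $x$ to $x^0$ is $O(e^{-\delta_0T_0})$. Fix $T_0$ so large that (b) applies to $x$. After a gauge transformation, we have $x=\Phi_\infty(\xi_\infty)$, where $\cF_\infty(\xi_\infty)=0$ and the limit of $\xi_\infty$ on $K_\infty$ is zero. Since $x$ is regular and rigid, $D\cF_\infty(\xi_\infty)$ is invertible.

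Let $\xi_T$ be obtained by cutting off $\xi_\infty$ on the band $[T-2,T-1]$. Then $\cF_T(\xi_T)$ is supported in this band. Its norm is bounded by a multiple of the weighted norm of $\xi_\infty$ there. Hence
\begin{equation}\label{error}
\|\cF_T(\xi_T)\|\to0\qquad\text{as }T\to\infty .
\end{equation}
For large $T_1$, the operator $D\cF_\infty(\xi_{T_1})$ is invertible, with a bound independent of $T_1$. It has the form required in Lemma \ref{lin-glue}. So $D\cF_T(\xi_{T_1})$ is invertible for large $T$, with a bound independent of $T_1$ and $T$. By (a), this operator is as close as we wish to $D\cF_T(\xi_T)$ once $T_1$ is large and $T\geq T_1$. Thus the operators $D\cF_T(\xi_T)$ have uniformly bounded inverses.

By (a), \eqref{error} and the contraction principle, there is $r>0$ such that, for large $T$, the map $\cF_T$ has exactly one zero within distance $r$ of $\xi_T$. Its distance from $\xi_T$ tends to zero. This zero is a regular solution $x_T$, and $x_T$ converges to $x$. Its linearization is joined to $D\cF_T(\xi_{T_1})$ through invertible operators. So its sign agrees with that of $x$, by the definition of the isomorphism $\Lambda(P)\cong\Lambda(P^\pm)$.

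\paragraph{Step 4: uniqueness.} Let $y_i$ converge to $x$ as in Step 1. On $\{t\geq t_0+2\}$, use the gauges of Lemma \ref{decay}. The classes of the resulting constant pairs converge to $[\theta]$. We may therefore take these pairs to be $\sigma(h_i)$, with $h_i\to0$, so that
\begin{equation}\label{uniform}
|\nabla^k(y_i-\sigma(h_i))|\leq c_k'e^{-\delta_0t}.
\end{equation}
A subsequence converges in these gauges on compact sets. The limit differs from $\Phi_\infty(\xi_\infty)$ by a gauge transformation. Both pairs converge to the irreducible pair $\theta$, so this transformation differs from the identity by an element of the weighted space. Apply cutoffs of it to the $y_i$, and patch the result with the gauges in which $y_i$ converges on the rest of the domain.

Since $\delta<\delta_0$, the bound \eqref{uniform} and dominated convergence now give $\|\Phi_{T_i}^{-1}(y_i)-\xi_{T_i}\|\to0$. By (b) and \eqref{error}, this remains true after the gauge conditions are imposed. The uniqueness in Step 3 shows that $y_i=x_{T_i}$ for large $i$.

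Steps 1 and 4 show that $x\mapsto x_T$ is surjective for large $T$. It is injective because $x_T$ converges to $x$. \qed

\section{Perturbations}\label{pert-sec}

In this section we prove Proposition \ref{trans}.

Choose $J_0$ so that the simple stable maps of genus zero are regular, and their evaluation maps are transverse to the pseudocycles $V_a$ and to the manifolds covering their limit sets \cite[Chapter 6]{MS}. The simple stable maps with two marked points and energy at most $k/2$ form strata of dimension at most $n+4k-2$. Hence, for every $k\geq0$, the set $Z_k$ is covered by the images of countably many manifolds of dimension at most
\begin{equation}\label{dimZ}
n-|a|+4k-2 .
\end{equation}

Let $X$ be the 4-manifold of a domain; it is connected. Choose a large connected compact region $X_0$ in its interior, which avoids a collar of the seams. For the last assertion of the proposition, we take the same $X_0$ for all $T\leq\infty$, disjoint from the part over $K_T^\pm$ or $K_\infty$. For a family, we take $X_0$ to contain the compactly supported perturbations and the finite gauge theoretic necks that are already present. Choose also a small disc $\Delta\subset R_-$ in the collar, away from the seams.

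We use two kinds of perturbations.
\begin{itemize}
\item Holonomy perturbations as in \cite[\S6.2]{DFL}, completed to a Banach space as in \cite[\S3]{Kr}. They are supported in balls in $X_0$. The loops run from such a ball to $\Delta\times C$, traverse a loop there, and return along the same path. Our gauge transformations lift to determinant one transformations over $\Delta\times C$, so these perturbations are invariant.
\item Inhomogeneous terms in the Cauchy--Riemann equation. They are supported in small discs away from the seams and from $K^\pm_T$ or $K_\infty$, with at least one disc in each component of $R_+$.
\end{itemize}
The connection of a solution is irreducible over $\Delta\times C$. Otherwise, unique continuation for the ASD equation in the collar \cite[\S4.3.4]{DK} would extend the reduction to a fiber over a seam, where the connection is flat and irreducible. Consequently the holonomy perturbations span the fiber of the bundle of self-dual forms at every interior point of $X_0$ \cite[Lemma 13]{Kr}.

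We claim that the universal moduli space is cut out transversely, and that evaluation at $p$ is a submersion on it. Suppose that a triple annihilates the image of the combined linearization. It consists of a self-dual form on $X$, a section over the holomorphic part of the domain, and a covector at $u(p)$.

The section vanishes on the chosen discs. By unique continuation it vanishes away from $p$. The self-dual form vanishes on $X_0$, so the terms of the adjoint equation which come from the compactly supported perturbations vanish. By Aronszajn's theorem \cite{Ar}, the form also vanishes on the unperturbed product regions, including those over $K^\pm_T$ or $K_\infty$. What remains is supported on the gauge theoretic end, and on the parts of $\R\times Y_0$ and $\R\times Y_0'$ in the mixed ends. In the latter case it extends by zero to a cylinder over a closed 3-manifold. In both cases it vanishes on a slice, and hence everywhere by \cite[Lemma 7.1.3]{KM:book}. The covector now annihilates all possible values of $\nu(p)$, so it vanishes too. This proves the claim.

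By the Sard--Smale theorem, there is a residual set of perturbations for which the moduli spaces are regular, and evaluation at $p$ is transverse to the $V_a$ and to the manifolds covering the $Z_k$. By \eqref{dimZ}, the solutions excluded in Definition \ref{regular}(ii) form spaces of dimension at most
\[
(|a|+1-4k)+(n-|a|+4k-2)-n=-1,
\]
so they do not occur. Intersecting countably many residual sets gives the last assertion of the proposition. The same argument applies to a compact family, relative to its ends. Near a degeneration with regular pieces, the family is already regular by the index count of Subsection \ref{comp-sec} and ordinary gluing. \qed

\section{Extensions of the main theorem}\label{ext-sec}

\subsection{The $\mu$-operators}\label{mu-sec}

By (G3) and Theorem \ref{main}, the operator $\mu(c)$ corresponds under $\bN$ to the action of $\Psi^{-1}D(c)$. We now compute this element.

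\begin{lemma}\label{kirwan}
Let $g\geq2$ and $c\in H^k(B\cG;\Z)$. If $k\leq3$, then $\Psi^{-1}D(c)=c|_M$. If $k=4$, then $\Psi^{-1}D(c)-c|_M$ is an integer multiple of $q$.
\end{lemma}

\begin{proof}
Write $\Psi^{-1}D(c)=\sum_jb_jq^j$, with $b_j\in H^{k-4j}(M;\Z)$. By \eqref{pairing}, for every $a\in H^{n-k+4j}(M;\Z)$ we have
\[
\int_Ma\cup b_j=\tau\big(\Psi(aq^{-j})\,D(c)\big).
\]
Lemma \ref{sphere} and Poincar\'e duality show that $b_j=0$ for $j<0$, and that $b_0=c|_M$. For $j>0$, the degree $k-4j$ is negative unless $k=4$ and $j=1$.
\end{proof}

To find the multiple of $q$, we use two known computations. Put $\widehat\beta=\beta+r_gq$.
\begin{itemize}
\item[(E1)] For $g\geq1$, the eigenvalues of $\mu(\beta)$ on the instanton Floer homology of $S^1\times C$ with complex coefficients lie in $\{8,-8\}$ \cite{Mu1}.
\item[(E2)] On $QH^*(M)\otimes\bC$ with $q=1$, the simultaneous eigenvalues of $(\alpha,\widehat\beta)$ satisfy
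\[
|\alpha|=4k,\qquad\widehat\beta=(-1)^{g+k}\,8
\]
for some integer $0\leq k\leq g-1$, where $|\alpha|$ denotes the modulus of the eigenvalue. Every such $k$ occurs.
\end{itemize}
For $g\geq3$, statement (E2) follows from \cite[Corollary 21]{Mu2} and the list of eigenvalues in \cite{Mu1}. For $g=2$, the space $M$ is an intersection of two quadrics in $\bC\mathbf P^5$, and
\[
\beta=-\alpha\cup\alpha,\qquad\alpha*\alpha=\alpha\cup\alpha+4q .
\]
The minimal polynomial of $\alpha$ for the quantum product is $\alpha^4-16q\alpha^2$ \cite{Don:alg}. Hence $\widehat\beta=8q-\alpha*\alpha$, which gives (E2). For $g=1$, the space $M$ is a point and (E2) is immediate. By homogeneity, setting $q=-1$ changes the sign of the eigenvalue of $\widehat\beta$ and preserves the modulus of the eigenvalue of $\alpha$.

\begin{proof}[Proof of Theorem \ref{mu-thm} for $g\geq2$]
The claims for $\alpha$ and $\psi_\ell$ follow from Lemma \ref{kirwan}. That lemma also gives $\Psi^{-1}D(\beta)=\widehat\beta+rq$ for some integer $r$. By (G2) and (E2), both $\epsilon_C(r+8)$ and $\epsilon_C(r-8)$ are eigenvalues of $\mu(\beta)$ for $Y_\#=S^1\times C$. By (E1), we have $|r+8|=|r-8|=8$. Thus $r=0$.
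\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{mu-thm} for $g=1$]
Here $M$ is a point. Modulo our gauge group, $S^1\times C$ has a single flat connection, and it is non-degenerate. So $\bA^k(C)$ is $\Z$ if $k$ is divisible by four, and is zero otherwise. The generators in different degrees are the same critical point with different caps. They act by the same counts on $W$, up to an overall sign, because the orientations are compatible with gluing paths to all three ends. The generator in degree zero is the unit. Hence every generator acts by $\pm\mathrm{id}$ up to homotopy, and $\bA^*(C)$ is a Laurent polynomial ring.

By (E1), $D(\beta)$ is eight times a generator of $\bA^4(C)$. Define $\Psi(q)$ by $D(\beta)=-8\Psi(q)$. Since $M$ contains no sphere, we {\it define} $\epsilon_C$ to be the sign by which $\Psi(q)$ acts, and let $q$ act on $C_S$ by this sign. The classes $\alpha$, $\psi_\ell$ and $\beta$ vanish on $M$, and $D(\alpha)=D(\psi_\ell)=0$ by degree. Both theorems follow from (G3).
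\end{proof}

\subsection{Eigenvalues and orientations}

\begin{proof}[Proof of Corollary \ref{sharp}]
By Theorem \ref{mu-thm} and (E2), the eigenvalues of $\mu(\beta)$ on $\rI_*(Y_\#,E_\#)\otimes\bC$ lie in $\{8,-8\}$. If $g=1$, then $m^S_\beta=0$. If $g=2$, the eigenvalues of $m^S_\beta$ lie in $\{4\epsilon_C,-12\epsilon_C\}$. In both cases the two spectra are non-empty and disjoint.
\end{proof}

\begin{proof}[Proof of Corollary \ref{signs}]
On homology with complex coefficients, the $\mu$-operators depend only on homology classes in $Y_\#$. Since $Y_\#$ is connected, $\Sigma_0$ and $\Sigma_1$ give the same operator $\mu(\beta)$. Since $\Sigma_0+\Sigma_1$ bounds $Y$, their operators $\mu(\alpha)$ differ by a sign. Choose a common eigenvector of these commuting operators. The eigenvalues of the two operators $\mu(\alpha)$ have the same modulus $4k$. By Theorem \ref{mu-thm} and (E2), the eigenvalue of $\mu(\beta)$ equals
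\[
\epsilon_{\Sigma_i}(-1)^{g_i+k}\,8
\]
both for $i=0$ and for $i=1$. Comparing the two expressions proves the corollary.
\end{proof}

\begin{thebibliography}{DFL21b}

\bibitem[Aro57]{Ar} N.~Aronszajn, \emph{A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order}, J. Math. Pures Appl. \textbf{36} (1957), 235--249.

\bibitem[AB83]{AB} M.~F.~Atiyah and R.~Bott, \emph{The Yang--Mills equations over Riemann surfaces}, Philos. Trans. Roy. Soc. London Ser. A \textbf{308} (1983), 523--615.

\bibitem[BC09]{BC} P.~Biran and O.~Cornea, \emph{Rigidity and uniruling for Lagrangian submanifolds}, Geom. Topol. \textbf{13} (2009), 2881--2989.

\bibitem[DFL21a]{DFL} A.~Daemi, K.~Fukaya and M.~Lipyanskiy, \emph{Lagrangians, SO(3)-instantons and the Atiyah--Floer conjecture}, arXiv:2109.07032.

\bibitem[DFL21b]{DFL:mix} A.~Daemi, K.~Fukaya and M.~Lipyanskiy, \emph{Lagrangians, SO(3)-instantons and mixed equation}, arXiv:2109.07038.

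\bibitem[Don95]{Don:alg} S.~K.~Donaldson, \emph{Floer homology and algebraic geometry}, in: Vector bundles in algebraic geometry, London Math. Soc. Lecture Note Ser. 208, 1995, 119--138.

\bibitem[Don02]{Don:book} S.~K.~Donaldson, \emph{Floer homology groups in Yang--Mills theory}, Cambridge University Press, 2002.

\bibitem[DK90]{DK} S.~K.~Donaldson and P.~B.~Kronheimer, \emph{The geometry of four-manifolds}, Oxford University Press, 1990.

\bibitem[DS94]{DS} S.~Dostoglou and D.~A.~Salamon, \emph{Self-dual instantons and holomorphic curves}, Ann. of Math. \textbf{139} (1994), 581--640.

\bibitem[Kro05]{Kr} P.~B.~Kronheimer, \emph{Four-manifold invariants from higher-rank bundles}, J. Differential Geom. \textbf{70} (2005), 59--112.

\bibitem[KM07]{KM:book} P.~B.~Kronheimer and T.~S.~Mrowka, \emph{Monopoles and three-manifolds}, Cambridge University Press, 2007.

\bibitem[KM11]{KM:unknot} P.~B.~Kronheimer and T.~S.~Mrowka, \emph{Khovanov homology is an unknot-detector}, Publ. Math. IH\'ES \textbf{113} (2011), 97--208.

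\bibitem[LL13]{LL} Y.~Lekili and M.~Lipyanskiy, \emph{Geometric composition in quilted Floer theory}, Adv. Math. \textbf{236} (2013), 1--23.

\bibitem[Lip14]{Lip} M.~Lipyanskiy, \emph{Gromov--Uhlenbeck compactness}, preprint, 2014.

\bibitem[MS12]{MS} D.~McDuff and D.~A.~Salamon, \emph{$J$-holomorphic curves and symplectic topology}, second edition, American Mathematical Society, 2012.

\bibitem[Mu\~n99a]{Mu1} V.~Mu\~noz, \emph{Ring structure of the Floer cohomology of $\Sigma\times S^1$}, Topology \textbf{38} (1999), 517--528.

\bibitem[Mu\~n99b]{Mu2} V.~Mu\~noz, \emph{Quantum cohomology of the moduli space of stable bundles over a Riemann surface}, Duke Math. J. \textbf{98} (1999), 525--540.

\bibitem[PSS96]{PSS} S.~Piunikhin, D.~A.~Salamon and M.~Schwarz, \emph{Symplectic Floer--Donaldson theory and quantum cohomology}, in: Contact and symplectic geometry, Cambridge University Press, 1996, 171--200.

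\bibitem[Sal99]{Sal} D.~A.~Salamon, \emph{Quantum products for mapping tori and the Atiyah--Floer conjecture}, Amer. Math. Soc. Transl. Ser. 2 \textbf{196} (1999), 199--235.

\bibitem[Wue26]{Wu} B.~J.~Wuebben, \emph{Cobordism maps and Atiyah--Floer isomorphisms for framed instanton homology I}, arXiv:2611.10002.

\end{thebibliography}
\end{document}
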